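# Rigidity up to the Felli–Schneider curve for the weighted critical $p$-Laplace equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify the positive solutions of the Euler–Lagrange equation of the $L^p$ Caffarelli–Kohn–Nirenberg inequality in the sharp range of weights, for all dimensions $d\ge5$ and all $1+\frac1{4d}\le p<d$. No minimality, stability or condition at infinity is assumed. The result also holds for $d=3,4$ when the effective dimension is large enough. The main tool is a Bochner inequality corrected by a vector field tangent to level sets. It also yields an Alexandrov theorem for power weights.

## 1. Introduction

Let $d\ge3$, $1<p<d$, $a<\frac{d-p}{p}$ and $a<b<a+1$. Put $p'=\frac p{p-1}$ and
$$
n=\frac d{1+a-b}>d,\qquad q=\frac{np}{n-p},\qquad \alpha=\frac{d-p-ap}{n-p},\qquad \alpha_{FS}=\sqrt{\frac{d-1}{n-1}} .
$$
The Euler–Lagrange equation of the Caffarelli–Kohn–Nirenberg inequality is
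$$
-\operatorname{div}\big(|x|^{-ap}|\nabla u|^{p-2}\nabla u\big)=|x|^{-bq}u^{q-1}\qquad\text{in }\mathbb R^d\setminus\{0\}.\tag{1}
$$
By a solution we mean a weak solution in $C^1(\mathbb R^d\setminus\{0\})$. Since $q<\frac{dp}{d-p}$, every $W^{1,p}_{\rm loc}$ solution has this regularity [Se, To]. A positive solution is smooth where its gradient is nonzero. Equation (1) has the radial solutions
$$
U_\lambda(x)=\left(\frac{\alpha\, n^{1/p}\big(\frac{n-p}{p-1}\big)^{1/p'}\lambda}{1+(\lambda|x|^{\alpha})^{p'}}\right)^{\frac{n-p}p},\qquad\lambda>0 .
$$
The rigidity problem asks when these are the only positive solutions of finite energy.

### Known results

* If $\alpha>\alpha_{FS}$, the optimizers of the inequality are nonradial, so rigidity fails. This is due to Felli and Schneider [FS] for $p=2$, and to Caldiroli and Musina [CM] in general.
* For $p=2$, Dolbeault, Esteban and Loss [DEL] proved rigidity for all $\alpha\le\alpha_{FS}$. See [CP] for results without finite energy when $p=2$ and $n$ is small.
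* For general $p$, Ciraolo and Corso [CC] proved rigidity in the smaller range $\alpha^2\le\frac{d-2}{n-2}$, under a further restriction on the parameters. This is exactly the range in which the associated Bakry–Émery Ricci tensor is nonnegative.
* Very recently, Fan, Li and Zhang [FLZ] proved that *optimizers* are radial for all $1<p<d$ and $\alpha\le\alpha_{FS}$. Their proof uses rearrangement and does not apply to other solutions.

To my knowledge, for $p\neq2$ the solutions of (1) have not been classified anywhere in the range $\frac{d-2}{n-2}<\alpha^2\le\frac{d-1}{n-1}$.

### New results

We assume
$$
d\ge5,\qquad\text{or}\quad d=4,\ n\ge7,\qquad\text{or}\quad d=3,\ n\ge9. \tag{D}
$$

**Theorem 1.** *Assume (D), $1+\frac1{4d}\le p<d$ and $\alpha\le\alpha_{FS}$. Let $u$ be a positive solution of (1) with $\int_{|x|<1}|x|^{-bq}u^q\,dx<\infty$. Then $u=U_\lambda$ for some $\lambda>0$.*

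Together with [CM], this solves the rigidity problem for all admissible $(a,b)$ when $d\ge5$ and $1+\frac1{4d}\le p<d$: **rigidity holds if and only if $\alpha\le\alpha_{FS}$.** The hypothesis at the origin cannot be dropped, because a multiple of $|x|^{-\alpha(n-p)/p}$ solves (1).

The theorem does not cover $1<p<1+\frac1{4d}$, the dimension $d=2$, or small $n$ in dimensions $3$ and $4$. I do not settle those cases.

The second result is the geometric counterpart of Theorem 1.

**Theorem 2.** *Let $n>d$, assume (D), and let $0<\alpha\le\alpha_{FS}$. Let $\Omega\subset\mathbb R^d$ be a bounded smooth domain with $0\notin\partial\Omega$. If $\Omega$ is stationary for $\int_{\partial\Omega}|x|^{\alpha(n-1)-d+1}$ at fixed $\int_\Omega|x|^{\alpha n-d}$, then $\Omega$ is a ball centred at the origin.*

In [FLZ] this is proved, without (D), for minimizers and for stationary radial graphs. Theorem 2 requires neither minimality nor star-shapedness.

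### Method

The main idea comes from Lin and Ma's solution [LM] of Véron's problem for a quasilinear equation on the sphere. They combine a Bochner identity for a nonlinear vector field with lower-order divergence identities, keeping several parameters free. One parameter cancels the quadratic gradient term against the Ricci term, a second cancels the indefinite cubic term, and the remainder is handled by completing squares.

We use this scheme to compensate for the negative curvature in the Obata identity for (1). For $p=2$, the compensation in [DEL] comes from integrating by parts on the spheres $|x|=\text{const}$. For $p\ne2$ the radial and angular derivatives are coupled, so we work instead on the *level sets of the solution*. A field tangent to the level sets can be multiplied by any function of the solution without creating new terms, and $p$ then enters only through one constant.

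## 2. The cone and the Obata identity

Write
$$
m=d-1,\quad N=n-1,\quad \kappa=\alpha^{-2},\quad\kappa_0=\frac Nm,\quad \ell=\frac{n-p}p .
$$
The condition $\alpha\le\alpha_{FS}$ reads $\kappa\ge\kappa_0$. As in [DEL, CC], set $r=|x|^\alpha$ and
$$
g=dr^2+\alpha^2r^2g_{\mathbb S^m}=\alpha^2|x|^{2\alpha-2}dx^2,\qquad d\mu=r^{n-d}\,d\mathrm{vol}_g .
$$
From now on $\nabla$ refers to $g$, and $\operatorname{div}_\mu$ is the divergence with respect to $\mu$. After multiplying $u$ by $\alpha^{-\ell}$, equation (1) becomes
$$
-\Delta_{p,\mu}u:=-\operatorname{div}_\mu(|\nabla u|^{p-2}\nabla u)=u^{q-1}.\tag2
$$

For a function $v$, put $X=|\nabla v|^{p-2}\nabla v$ and $S=|X|$. Where $v$ is smooth and $\nabla v\ne0$, define
$$
P=\operatorname{div}_\mu X,\qquad W=\nabla_XX-\frac PnX,\qquad \mathcal B=\operatorname{div}_\mu(\nabla_XX)-X(P)-\frac{P^2}n .
$$
These definitions give
$$
\operatorname{div}_\mu W=\mathcal B+\tfrac{n-1}nX(P).\tag3
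$$

If $u$ solves (2) and $v=u^{-1/\ell}$, then, weakly on the whole cone,
$$
\operatorname{div}_\mu X=P=\frac1v\Big(\frac n{p'}|\nabla v|^p+\ell^{1-p}\Big).\tag4
$$
Since $|\nabla v|^p=|X|^{p'}$, we have $X(|\nabla v|^p/p')=g(\nabla_XX,\nabla v)$. Differentiating (4) therefore gives $X(P)=\frac nv\,g(W,\nabla v)$. With (3) this yields
$$
\operatorname{div}_\mu(v^{1-n}W)=v^{1-n}\mathcal B\qquad\text{on }\{\nabla v\ne0\}.\tag5
$$
This is the identity of Obata and Serrin–Zou [SZ], as used in [CC]. When $\alpha^2>\frac{d-2}{n-2}$, the quantity $\mathcal B$ has no sign.

**Level sets on the cylinder.** Let $t=\log r$ and $\bar g=r^{-2}g=dt^2+\alpha^2g_{\mathbb S^m}$. Its Ricci tensor is $\overline{\rm Ric}=(m-1)\kappa(\bar g-dt^2)$.

All quantities attached to a regular level set $\Sigma$ of $v$ are computed in $\bar g=\langle\cdot,\cdot\rangle$. Let $\nu=\bar\nabla v/|\bar\nabla v|$, $L=\bar\nabla\nu|_{T\Sigma}$ and $H=\operatorname{tr}L$. Put
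$$
z=\langle\nu,\partial_t\rangle,\qquad T=\partial_t-z\nu,\qquad y=|T|,\qquad\text{so that } y^2+z^2=1 .
$$
Thus $y=0$ exactly where $\nabla v$ is radial. Since $\partial_t$ is parallel and $\nu$ is a normalized gradient,
$$
\nabla^\Sigma T=-zL,\qquad\nabla^\Sigma z=LT,\qquad\bar\nabla_\nu\nu=\nabla^\Sigma\log|\bar\nabla v| .\tag6
$$
The Codazzi equation gives
$$
(\operatorname{div}_\Sigma L-dH)(T)=\overline{\rm Ric}(\nu,T)=-(m-1)\kappa zy^2.\tag7
$$

## 3. A corrected Bochner inequality

No equation for $v$ is used in this section.

**Proposition 3.** *Assume (D), $1+\frac1{4d}\le p<d$ and $\kappa\ge\kappa_0$. Let $v$ be smooth, with $\nabla v\neq0$, on an open subset of the cone. There is a smooth vector field $Y$, tangent to the level sets of $v$ and vanishing where $y=0$, such that*
$$
\mathcal B+\operatorname{div}_\mu Y\ \ge\ c_*\,\frac{S^2y^4}{r^2},\qquad |Y|_g\le CS\Big(|\nabla X|+\frac Sr\Big).
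$$
*The constants $c_*,C>0$ depend only on $d,n,p$.*

### Step 1. The uncorrected term

Put $\omega=\nabla^\Sigma\log|\nabla v|_g$ and $\zeta=\nu(\log S)-z$. Commuting derivatives gives
$$
\operatorname{div}_\mu(\nabla_XX)-X(P)=\operatorname{tr}\big((\nabla X)^2\big)+\big({\rm Ric}_g-(N-m)\nabla^2\log r\big)(X,X).
$$
The shape operator of $\Sigma$ in the metric $g$ is $(L+zI)/r$. After division by $S^2/r^2$, the terms that make up $\mathcal B$ are
$$
\begin{aligned}
\operatorname{tr}\big((\nabla X)^2\big)&:\quad(\zeta+z)^2+2(p-1)|\omega|^2+|L+zI|^2,\\
{\rm Ric}_g(X,X)&:\quad(m-1)(\kappa-1)y^2,\\
\nabla^2\log r\,(X,X)&:\quad y^2-z^2,\\
P^2&:\quad(\zeta+H+nz)^2 .
\end{aligned}
$$
In $\mathcal B$, all terms containing $z$ cancel. Since $\zeta^2-(\zeta+H)^2/n\ge-H^2/N$, we obtain
$$
\frac{r^2}{S^2}\mathcal B\ge|L|^2-\frac{H^2}N+2(p-1)|\omega|^2+\big((m-1)\kappa-N+1\big)y^2.\tag8
$$

### Step 2. The correction

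Set
$$
c=1-\frac mN,\qquad\delta=\frac c{m-1},\qquad\vartheta=\frac{N-2}{m+2},\qquad\sigma=\frac{m+4}{m+2}\,\tau .
$$
Here $\tau=\frac12$ if $m=4$ and $N<5$, and $\tau=0$ otherwise. Regarding $y^2=1-z^2$ as a function of $z$, define
$$
f(z)=z(1+\sigma y^2),\qquad h(z)=\vartheta y^2(1+\tau y^2),
$$
$$
V=\delta f\,(HT-LT)+c\,h\,T,\qquad Y=r^{-2}S^2V .
$$
The bound on $|Y|_g$ follows from $S|L+zI|/r\le|\nabla X|$.

We have $d\mu=r^n\,d\mathrm{vol}_{\bar g}$ and $|\bar\nabla v|=r|\nabla v|_g$. By (6), $\operatorname{div}_{\bar g}V=\operatorname{div}_\Sigma V-\langle V,T+\omega\rangle$. Hence
$$
\frac{r^2}{S^2}\operatorname{div}_\mu Y=\operatorname{div}_\Sigma V+\big\langle V,(N-2)T+(2p-3)\omega\big\rangle .\tag9
$$
By (6) and (7),
$$
\begin{aligned}
\operatorname{div}_\Sigma V={}&\delta fz\big[(m-1)\kappa y^2-H^2+|L|^2\big]+\delta f'\big[H\langle LT,T\rangle-|LT|^2\big]\\
&+c\big[h'\langle LT,T\rangle-hzH\big].
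\end{aligned}\tag{10}
$$
In the sum of (8) and (9), the coefficient of $\kappa$ is $(m-1+cfz)y^2\ge0$. For a lower bound we may therefore replace $\kappa$ by $\kappa_0$. Note that $(m-1)\kappa_0-N+1=-c\kappa_0$.

### Step 3. The cancellations

At a given point write $T=ye$, where $e$ is a unit tangent vector, arbitrary if $y=0$. Decompose
$$
Le=(k+\beta)e+\psi,\qquad \omega=\omega_1e+\omega^\perp,\qquad \psi,\omega^\perp\perp e,
$$
where the block of $L$ on $e^\perp\subset T\Sigma$ is $kI+L^\circ$, with $L^\circ$ trace-free. Put $E=mk^2+2k\beta$. Then $H=mk+\beta$, and
$$
\begin{aligned}
|L|^2-H^2/N&=cE+(1-\tfrac1N)\beta^2+2|\psi|^2+|L^\circ|^2,\\
H^2-|L|^2&=(m-1)E-2|\psi|^2-|L^\circ|^2,\\
H\langle LT,T\rangle-|LT|^2&=y^2\big((m-1)k(k+\beta)-|\psi|^2\big),\\
V&=cy(fk+h)e-\delta fy\psi .
\end{aligned}
$$
Substituting into (8)–(10) gives $\frac{r^2}{S^2}(\mathcal B+\operatorname{div}_\mu Y)\ge Q_0+Q_1$, where
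$$
\begin{aligned}
Q_0={}&(1+\delta fz)|L^\circ|^2+\big(2+\delta(2fz-y^2f')\big)|\psi|^2\\
&-(2p-3)\delta fy\langle\psi,\omega^\perp\rangle+2(p-1)|\omega^\perp|^2,\\[4pt]
Q_1={}&(1-\tfrac1N)\beta^2+2(p-1)\omega_1^2+c\Big\{(1-fz)(E-\kappa_0y^2)+y^2(f'k+h')(k+\beta)\\
&\qquad-hz(mk+\beta)+(fk+h)\big((N-2)y^2+(2p-3)y\omega_1\big)\Big\}.
\end{aligned}
$$
Here
$$
1-fz=y^2(1-\sigma z^2),\qquad f'=1+\sigma y^2-2\sigma z^2,\qquad h'=-2\vartheta z(1+2\tau y^2).
$$

By the choice of $\delta$, the indefinite quadratic expression $E-\kappa_0y^2$ now carries a factor $y^2$. By the choice of $\vartheta$ and $\sigma$, the cubic term vanishes: the coefficient of the monomial $k$ inside the braces is
$$
y^2h'-mhz+(N-2)fy^2=zy^2\big[(N-2)(1+\sigma y^2)-\vartheta\big(m+2+(m+4)\tau y^2\big)\big]=0 .
$$

Put
$$
\xi=yk,\qquad\eta=\vartheta y^2,\qquad K=\frac{\kappa_0}{\vartheta^2}=\frac{N(m+2)^2}{m(N-2)^2}.
$$
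The expression in braces equals
$$
\beta(B_1y\xi-B_2z\eta)+(2p-3)\omega_1\big(f\xi+(1+\tau y^2)y\eta\big)+D_1\xi^2+D_2\eta^2,
$$
with
$$
\begin{aligned}
B_1&=3+\sigma y^2-4\sigma z^2,& D_1&=m+1+\sigma y^2-(m+2)\sigma z^2,\\
B_2&=3+5\tau y^2,& D_2&=(m+2)(1+\tau y^2)-K(1-\sigma z^2).
\end{aligned}
$$
Completing the squares in $\beta$ and $\omega_1$ gives
$$
\frac{Q_1}c\ge D_1\xi^2+D_2\eta^2-\frac{N-m}{4(N-1)}(B_1y\xi-B_2z\eta)^2-c\Lambda\big(f\xi+(1+\tau y^2)y\eta\big)^2,\tag{11}
$$
where
$$
\Lambda=\frac{(2p-3)^2}{8(p-1)}=\frac{p-2}2+\frac1{8(p-1)} .
$$
The function $\Lambda$ is convex in $p$. Checking the two endpoints shows that $\Lambda\le d/2$ on $[1+\frac1{4d},d]$.

### Step 4. Positivity

We first show that $Q_0\ge0$. We have $fz\ge0$ and $2fz-y^2f'=2-y^2B_1$.

* If $\tau=0$, then $B_1=3$, $|fy|\le\frac12$ and $\delta\le\frac1{d-2}$.
* If $\tau=\frac12$, then $B_1\le\frac{11}3$, $|fy|\le1$ and $\delta\le\frac1{15}$.

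In both cases the coefficient of $|\psi|^2$ is at least $1$, and $\Lambda\delta^2f^2y^2\le1$. Hence $Q_0\ge0$.

It remains to bound the right side of (11) below by a positive multiple of $\eta^2$.

*Case $\tau=0$.* The right side of (11) is
$$
(m+1)\xi^2+(m+2-K)\eta^2-\frac{9(N-m)}{4(N-1)}(y\xi-z\eta)^2-c\Lambda(z\xi+y\eta)^2 .
$$
Since $(y\xi-z\eta)^2+(z\xi+y\eta)^2=\xi^2+\eta^2$, it suffices to prove
$$
M:=\max\Big\{\frac{9(N-m)}{4(N-1)},\frac{cd}2\Big\}<\min\{m+1,\ m+2-K\}.
$$
Clearly $M<m+1$.

Suppose $m\ge5$. Then $\frac{N^2}{(N-2)^2}\le\frac{m^2}{(m-2)^2}\le\frac{m^2}{m+2}$, so $K\le(m+2)m/N$. Also $\frac{9N}{4(N-1)}<3\le\frac d2$, so $M=cd/2$. Therefore $m+2-K\ge(m+2)c>M$.

For $m\le4$, both $M$ and $m+2-K$ increase with $N$, and the following bounds suffice.

| $m$ | range of $N$ | $M\le$ | $m+2-K\ge$ |
|---|---|---|---|
| 4 | $[5,6]$ | $9/10$ | $1$ |
| 4 | $[6,\infty)$ | $5/2$ | $21/8$ |
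| 3 | $[6,7]$ | $3/2$ | $15/8$ |
| 3 | $[7,\infty)$ | $9/4$ | $8/3$ |
| 2 | $[8,9]$ | $63/32$ | $20/9$ |
| 2 | $[9,\infty)$ | $9/4$ | $124/49$ |

*Case $\tau=\frac12$.* Now $m=4$, $4<N<5$, $\sigma=\frac23$ and $c<\frac15$. Moreover $9-K=9c\,\frac{N(N-1)}{(N-2)^2}\ge20c$. Hence
$$
D_1=z^2+\tfrac{17}3y^2,\qquad D_2=\big(6-\tfrac K3\big)z^2+(9-K)y^2\ge3z^2+20c\,y^2 .
$$
We have $|B_1|\le\frac{11}3$, $|B_2|\le\frac{11}2$ and $\frac{N-4}{4(N-1)}\le\frac1{16}$. By $(A+B)^2\le3A^2+\frac32B^2$, the first subtracted term in (11) is at most
$$
\tfrac{121}{48}y^2\xi^2+\tfrac{363}{128}z^2\eta^2 .
$$
Since $\Lambda\le\frac52$, the second is at most
$$
5c\big(f^2\xi^2+\tfrac94y^2\eta^2\big)\le\big(z^2+\tfrac{16}9y^2\big)\xi^2+\tfrac{45}4c\,y^2\eta^2 .
$$
As $\frac{121}{48}+\frac{16}9<\frac{17}3$, we conclude that $Q_1/c\ge\big(\frac{21}{128}z^2+\frac{35}4c\,y^2\big)\eta^2$. This proves Proposition 3. ∎

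## 4. A priori estimates

In this section $u$ is a positive solution of (2) with $\int_{r<1}u^q\,d\mu<\infty$, and $v=u^{-1/\ell}$. Constants may depend on $u$. Let
$$
A_R=\{R\le r\le2R\},\qquad A_R^*=\{R/2\le r\le4R\}.
$$
Besides the Harnack inequality [Se] and the interior $C^{1,\theta}$ estimates [To], we use two published results.

* **Serrin–Zou [SZ].** If $1<p<d$ and $p<q<\frac{dp}{d-p}$, every nonnegative solution of $-\Delta_pw=w^{q-1}$ in $\mathbb R^d$ is zero.
* **Cianchi–Maz'ya [CiM].** If $\Delta_pw=F\in L^2(2B)$ for a Euclidean ball $B$, then $Z=|Dw|^{p-2}Dw$ satisfies $\|Z\|_{W^{1,2}(B)}\le C(d,p,B)\big(\|F\|_{L^2(2B)}+\|Z\|_{L^1(2B)}\big)$.

**Lemma 4.** *Let $\Gamma=r^{-(n-p)/(p-1)}$. For all $R>0$:*

1. *$C^{-1}\min\{1,\Gamma\}\le u\le Cr^{-\ell}$.*
2. *$\sup_{A_R^*}u\le C\inf_{A_R^*}u$ and $r|\nabla u|\le Cu$.*
3. *$X\in W^{1,2}_{\rm loc}$ and $\int_{A_R}|\nabla X|^2d\mu\le CR^{n-2}\sup_{A_R^*}(S+r/v)^2$.*

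*Proof.* The upper bound follows from the blow-up argument of [PQS]. Equation (2) is invariant under $u\mapsto R^\ell u(Rr,\cdot)$, so it suffices to bound all positive solutions uniformly on $\{|x|=1\}$.

Suppose instead that $u_j(x_j)\to\infty$ with $|x_j|=1$. Put $M_j=u_j^{(q-p)/p}$. Let $x_j'$ maximize $(\frac12-|x-x_j|)M_j(x)$ on $\overline B_{1/2}(x_j)$, and let $\rho_j=\frac12(\frac12-|x_j'-x_j|)$. Then $M_j\le2M_j(x_j')$ on $B_{\rho_j}(x_j')$, and $\rho_jM_j(x_j')\to\infty$. A subsequence of $u_j(x_j'+\cdot/M_j(x_j'))/u_j(x_j')$ converges in $C^1_{\rm loc}(\mathbb R^d)$. The limit is a nonnegative solution of $-\Delta_pw=C_0w^{q-1}$ with $C_0>0$ and $w(0)=1$. This contradicts [SZ].

For the lower bound, note that $\Delta_{p,\mu}\Gamma=0$. Let $u_0=\min_{r=1}u$. Compare $u$ with $u_0\Gamma-\epsilon$ on $\{r>1\}$ and with $u_0-\epsilon\Gamma$ on $\{r<1\}$, and let $\epsilon\to0$.

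By part 1, $r^pu^{q-p}$ is bounded. Part 2 therefore follows from the Harnack and gradient estimates after scaling to a fixed annulus.

On a fixed annulus, $X$ is a smooth positive multiple of the Euclidean field $|Dv|^{p-2}Dv$. By (4), the Euclidean divergence of that field is $O(P+S)$. Thus [CiM] and scaling give $\int_{A_R}|\nabla X|^2d\mu\le CR^{n-2}\sup_{A_R^*}(S+rP)^2$. Finally, $rP\le C(S+r/v)$ by (4) and part 2. ∎

At the origin we use the following comparison functions. For $\gamma_-<\gamma_+$, $\epsilon>0$ and $j\ge1$, let
$$
\phi_j(t)=\epsilon^{-1}\log\big(e^{\epsilon\gamma_+t}+j^{-1}e^{\epsilon\gamma_-t}\big).
$$
They satisfy
$$
\gamma_-\le\phi_j'\le\gamma_+,\qquad0\le\phi_j''\le\epsilon(\gamma_+-\gamma_-)^2,\qquad e^{\phi_j}\ge j^{-1/\epsilon}r^{\gamma_-},
$$
and $e^{\phi_j}$ decreases to $r^{\gamma_+}$ as $j\to\infty$.

**Lemma 5.** *The function $u$ is bounded.*

*Proof.* Since $\ell q=n$, the integrability of $u^q$ and Lemma 4(2) give $r^\ell u\to0$ as $r\to0$.

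Take $\gamma_-=-\ell$ and $\gamma_+=-\min\{\ell/2,1/q\}$. For small $\epsilon$ there is $c_1>0$, independent of $j$, such that
$$
-r^pe^{-(p-1)\phi_j}\Delta_{p,\mu}e^{\phi_j}=|\phi_j'|^{p-2}\Big[|\phi_j'|\big(n-p-(p-1)|\phi_j'|\big)-(p-1)\phi_j''\Big]\ge c_1 .
$$
Choose $r_0$ so that $r^pu^{q-p}<c_1$ for $r\le r_0$.

The function $ue^{-\phi_j}$ tends to $0$ as $r\to0$. At an interior maximum in $\{r<r_0\}$ we would have $\nabla u\ne0$, so $u$ would be smooth there. Comparing second derivatives would give $u^{q-1}\ge c_1r^{-p}u^{p-1}$, which is false. The maximum is therefore attained on $\{r=r_0\}$. Letting $j\to\infty$ gives $u\le Cr^{\gamma_+}$, and hence $u^{q-1}\le C_1/r$ for $r\le1$.

For $\epsilon'>0$, the function
$$
\bar u=\max_{r=1}u+\int_r^1(C_1+\epsilon's^{1-n})^{1/(p-1)}\,ds
$$
satisfies $-\Delta_{p,\mu}\bar u=(n-1)C_1/r$. It grows like $\Gamma$ at the origin, so it exceeds $u$ there. By comparison, $u\le\bar u$ for $r\le1$. Let $\epsilon'\to0$. ∎

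**Lemma 6.** *If $\kappa\ge\kappa_0$, then $|\nabla u|\le Cr^{-1/m}$ for $r\le1$.*

*Proof.* We use the cylinder notation of Section 2 for the level sets of $u$. Put $\rho=|\bar\nabla u|=r|\nabla u|$, which is bounded by Lemmas 4 and 5. Where $\rho>0$, let $w=\log\rho$. Equation (2) reads
$$
H+(p-1)\nu(w)+(n-p)z=-F,\qquad F=e^{pt}u^{q-1}\rho^{1-p}.\tag{12}
$$
Differentiate (12) along $\nu$, using $\bar\nabla_\nu\nu=\nabla^\Sigma w$ and
$$
\nu(H)=\operatorname{div}_{\bar g}(\bar\nabla_\nu\nu)-|L|^2-\overline{\rm Ric}(\nu,\nu).
$$
With $\mathcal Lw=\bar\Delta w+(p-2)\bar\nabla^2w(\nu,\nu)$, the result is
$$
\mathcal Lw=|L|^2+(m-1)\kappa y^2+H\nu(w)-(p-2)|\nabla^\Sigma w|^2-(n-p)\langle\nabla^\Sigma w,T\rangle-\nu(F).
$$

Consider a point where $\bar\nabla w=\gamma\,\partial_t$ with $|\gamma|\le1$, and put $\Theta=n-p+(p-1)\gamma$. At this point $H=-\Theta z-F$. Also $|\nu(F)|\le CF$, because $\rho/u$ is bounded. Since $|L|^2\ge H^2/m$,
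$$
\mathcal Lw\ge z^2\,\Theta\Big(\frac\Theta m-\gamma\Big)+y^2\big[(m-1)\kappa-\gamma(\Theta-\gamma)\big]-CF.\tag{13}
$$

Let $\gamma_+=1-\frac1m$. For $0\le\gamma\le\gamma_+$ we have $N\gamma<\Theta\le N$ and $\gamma(\Theta-\gamma)<\gamma_+N\le(m-1)\kappa$. So the coefficients of $z^2$ and $y^2$ in (13) are positive. By continuity, there are $c_2>0$ and $\gamma_-\in(-1,0)$ such that both are at least $c_2$ for $\gamma\in[\gamma_-,\gamma_+]$. Choose $\epsilon$ so that $p\,\phi_j''\le c_2/2$.

The function $\rho e^{-\phi_j}$ tends to $0$ as $t\to-\infty$, so it attains its maximum $K_j$ on $\{t\le0\}$. If the maximum is attained at $t=0$, then $K_j\le\sup\rho$.

Otherwise we may assume $K_j>0$. At the maximum point, $\bar\nabla w=\phi_j'\partial_t$ and $\mathcal Lw\le p\,\phi_j''\le c_2/2$. Then (13) gives
$$
C^{-1}\le F\le Ce^{pt}\big(K_je^{\gamma_+t}\big)^{1-p}\le CK_j^{1-p}.
$$
In both cases $K_j$ is bounded independently of $j$. Letting $j\to\infty$ gives $\rho\le Cr^{1-1/m}$. ∎

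## 5. Proof of Theorem 1

Let $G=\{\nabla v\ne0\}$. On $G$ define $J=v^{1-n}(W+Y)$, with $Y$ from Proposition 3. Since $Y(v)=0$, identity (5) gives
$$
\operatorname{div}_\mu J=v^{1-n}(\mathcal B+\operatorname{div}_\mu Y)\ge c_*v^{1-n}\frac{S^2y^4}{r^2},\qquad|J|\le Cv^{1-n}S\Big(|\nabla X|+\frac Sr\Big).\tag{14}
$$

**The critical set.** Let $\varphi\ge0$ be smooth with compact support in the cone. Let $\chi:\mathbb R\to[0,1]$ be smooth, equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. The function $\varphi\,\chi(S/\epsilon)$ has compact support in $G$, so we may integrate it by parts against $\operatorname{div}_\mu J$.

Since $|\nabla S|\le|\nabla X|$, the term containing $\chi'$ is bounded by
$$
C_\varphi\int_{\operatorname{supp}\varphi\,\cap\,\{\epsilon\le S\le2\epsilon\}}\big(|\nabla X|^2+1\big)\,d\mu .
$$
This tends to $0$ with $\epsilon$, by Lemma 4(3) and dominated convergence. Fatou's lemma gives
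$$
\int_G\varphi\operatorname{div}_\mu J\,d\mu\le\int_G|\nabla\varphi|\,|J|\,d\mu.\tag{15}
$$

**The two ends.** Let $v_R=\min_{A_R^*}v$. By (14) and Lemma 4,
$$
I(R):=\frac1R\int_{A_R\cap G}|J|\,d\mu\le Cv_R^{1-n}R^{n-2}\sup_{A_R^*}\Big(S+\frac rv\Big)^2 .
$$

Near the origin, $v$ is bounded above and below by positive constants, by Lemmas 4 and 5. Lemma 6 and $p<d$ give $S\le Cr^{-(p-1)/m}\le C/r$. Condition (D) implies $n>5$, so $I(R)\le CR^{n-4}\to0$ as $R\to0$.

For large $R$, put $Z_R=v_R/R$. Lemma 4 gives $C^{-1}\le Z_R\le CR^{1/(p-1)}$, and $S+r/v\le CZ_R^{p-1}$ on $A_R^*$. Hence
$$
I(R)\le CR^{-1}Z_R^{2p-1-n}\le C\max\big\{R^{-1},R^{-\frac{n-p}{p-1}}\big\}\to0\qquad(R\to\infty).
$$

Now take $\varphi$ in (15) to be radial cutoffs that exhaust the cone. We obtain $\operatorname{div}_\mu J\equiv0$ on $G$, and (14) gives $y\equiv0$ on $G$. Outside $G$ the gradient vanishes. So the angular gradient of $v$ vanishes everywhere, and $v$ is radial.

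**The profile.** The function $r^{n-1}|u'|^{p-2}u'$ is strictly decreasing by (2). It tends to $0$ at the origin, because $ru'$ is bounded and $n>p$. Thus $v'>0$ everywhere, $X=S\partial_r$ and $Y=0$. Therefore
$$
0=\mathcal B=\frac{n-1}n\Big(S'-\frac Sr\Big)^2 .
$$
It follows that $S$ is a positive multiple of $r$, so $v=A+Br^{p'}$ with $B>0$. Equation (4) forces $nA(p'B)^{p-1}=\ell^{1-p}$. Undoing the normalization gives $u=U_\lambda$ with $\lambda^{p'}=B/A$. ∎

## 6. Proof of Theorem 2

We combine Proposition 3 for $p=2$ with Reilly's argument [Re].

Up to constant factors, the two functionals are the weighted area $|\partial\Omega|=\int_{\partial\Omega}r^{n-d}dA_g$ and the weighted volume $\mu(\Omega)$. All boundary integrals below use this weighted area. Stationarity means that the weighted mean curvature $H_\mu$ of $\partial\Omega$ in the cone is constant. The first variation under dilations of the cone then gives
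$$
N|\partial\Omega|=H_\mu\,n\mu(\Omega).\tag{16}
$$
In particular, $H_\mu>0$.

Let $v$ be a bounded solution of $\Delta_{2,\mu}v=n$ in $\Omega\setminus\{0\}$ with $v=0$ on $\partial\Omega$. If $0\in\Omega$, it is obtained by subtracting from $r^2/2$ a limit of uniformly bounded $\mu$-harmonic functions on $\Omega\cap\{r>\epsilon\}$. Comparison with $\epsilon r^{2-n}$ shows that $v\le0$. By Hopf's lemma, $S=|\nabla v|>0$ on $\partial\Omega$. Near the origin, interior estimates give $r|\nabla v|+r^2|\nabla^2v|\le C$. In particular,
$$
\int_{\partial\Omega}S=n\mu(\Omega).\tag{17}
$$

Put $J=W+Y$ on $G=\Omega\cap\{\nabla v\ne0\}$. Since $P=n$, identity (3) and Proposition 3 give $\operatorname{div}_\mu J\ge c_*S^2y^4/r^2$.

Let $\mathbf n$ be the outer $g$-unit normal of $\partial\Omega$. There $Y$ is tangent and $\nabla^2v(\mathbf n,\mathbf n)=n-H_\mu S$. Hence $g(J,\mathbf n)=S(N-H_\mu S)$.

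We integrate as in Section 5. The critical set contributes nothing. Neither does the origin, since $|J|\le Cr^{-3}$ and $n>4$. Using (17), the Cauchy–Schwarz inequality and (16),
$$
c_*\int_G\frac{S^2y^4}{r^2}\,d\mu\le\int_{\partial\Omega}S(N-H_\mu S)\le Nn\mu(\Omega)-H_\mu\frac{(n\mu(\Omega))^2}{|\partial\Omega|}=0 .
$$
Thus $y=0$ on $\partial\Omega$, and every boundary component is a sphere $\{r=R\}$. Such a sphere has $H_\mu=\pm N/R$. Since $H_\mu$ is a positive constant, there is only one component, and $\Omega$ is a centred ball. ∎

## References

[CC] G. Ciraolo, R. Corso, *Symmetry for positive critical points of Caffarelli–Kohn–Nirenberg inequalities*, Nonlinear Anal. 216 (2022); arXiv:2105.13691.

[CiM] A. Cianchi, V. Maz'ya, *Second-order two-sided estimates in nonlinear elliptic problems*, Arch. Ration. Mech. Anal. 229 (2018), 569–599.

[CM] P. Caldiroli, R. Musina, *Symmetry breaking of extremals for the Caffarelli–Kohn–Nirenberg inequalities in a non-Hilbertian setting*, Milan J. Math. 81 (2013), 421–430.

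[CP] G. Ciraolo, C. C. Polvara, *On the classification of extremals of Caffarelli–Kohn–Nirenberg inequalities*, arXiv:2410.09478.

[DEL] J. Dolbeault, M. J. Esteban, M. Loss, *Rigidity versus symmetry breaking via nonlinear flows on cylinders and Euclidean spaces*, Invent. Math. 206 (2016), 397–440.

[FLZ] S. Fan, G.-D. Li, J. Zhang, *Symmetry and symmetry breaking for the general-$p$ Caffarelli–Kohn–Nirenberg inequality*, arXiv:2611.38792.

[FS] V. Felli, M. Schneider, *Perturbation results of critical elliptic equations of Caffarelli–Kohn–Nirenberg type*, J. Differential Equations 191 (2003), 121–142.

[LM] D. Lin, X.-N. Ma, *Liouville type theorem for a class quasilinear $p$-Laplace type equation on the sphere*, arXiv:2211.03532.

[PQS] P. Poláčik, P. Quittner, P. Souplet, *Singularity and decay estimates in superlinear problems via Liouville-type theorems, I*, Duke Math. J. 139 (2007), 555–579.

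[Re] R. Reilly, *Applications of the Hessian operator in a Riemannian manifold*, Indiana Univ. Math. J. 26 (1977), 459–472.

[Se] J. Serrin, *Local behavior of solutions of quasi-linear equations*, Acta Math. 111 (1964), 247–302.

[SZ] J. Serrin, H. Zou, *Cauchy–Liouville and universal boundedness theorems for quasilinear elliptic equations and inequalities*, Acta Math. 189 (2002), 79–142.

[To] P. Tolksdorf, *Regularity for a more general class of quasilinear elliptic equations*, J. Differential Equations 51 (1984), 126–150.
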